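# Sublinear dimension reduction in ℓ₁ at every distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\alpha>1$, every $n$-point subset of $L_1$ embeds with distortion $\alpha$ into $\ell_1^k$ with $k\le n^{1/\alpha+o(1)}$. The previous bounds were linear in $n$ for every constant distortion. We also show that every $n$-point subset of $L_1$ embeds with distortion $1+\varepsilon$ into a normed space of dimension $n^{o(1)}$.

## 1. Introduction

Let $k(n,\alpha)$ be the least $k$ such that every $n$-point subset of $L_1$ embeds into $\ell_1^k$ with distortion at most $\alpha$.

### Previous results

- **Lower bounds.** Brinkman and Charikar [BC] proved $k(n,\alpha)\ge n^{c/\alpha^2}$. Andoni, Charikar, Neiman and Nguyen [ACNN] proved $k(n,1+\varepsilon)\ge n^{1-O(1/\log(1/\varepsilon))}$.
- **Upper bounds.** Newman and Rabinovich [NR] proved $k(n,1+\varepsilon)=O(n/\varepsilon^2)$. Andoni, Naor and Neiman obtained dimension $O(n/\alpha)$ at distortion $\alpha$, as reported in [NPS]. Dimension $O(\log n)$ suffices once $\alpha\ge C\sqrt{\log n}$, by passing through Hilbert space [CNR].
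- **Linear maps** require dimension $\Omega(n/\alpha^2)$ [CS].
- **Other exponents.** A recent preprint [O] obtains dimension $n^{o(1)}$ in $L_p$ for fixed $1<p<\infty$ and fixed distortion greater than 1. By [BC], that statement is false for $p=1$.

To my knowledge, it was open whether $k(n,\alpha)=o(n)$ for even one constant $\alpha$. See [N2] for a survey of the area.

### New results

We obtain a power saving at every distortion greater than 1.

**Theorem 1.** For every fixed $\alpha>1$, we have $k(n,\alpha)\le n^{1/\alpha+o(1)}$ as $n\to\infty$.

Together with the lower bounds, this shows that the exponent $\limsup_n \log k(n,\alpha)/\log n$ lies strictly between 0 and 1 for every $\alpha>1$. It tends to 1 as $\alpha\to1$ and to 0 as $\alpha\to\infty$.

If the target norm may be chosen freely, polynomial dimension is not needed.

**Theorem 2.** For every fixed $\varepsilon>0$, every $n$-point subset of $L_1$ embeds with distortion $1+\varepsilon$ into a normed space of dimension $n^{o(1)}$. The space can be taken of the form $\ell_1^B(\ell_\infty^m(\ell_1^k))$.

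Here the previous sublinear bound was $n^{O(1/\alpha)}$ at constant distortion $\alpha$. That bound holds for arbitrary metric spaces, and for them it is sharp [Ma]. Naor [N1, §4] suspected that such polynomial lower bounds cannot occur for subsets of $\ell_1$. Theorem 2 confirms this. It does not reach the polylogarithmic dimension that he conjectured.

We also give a bound for growing distortion.

**Theorem 3.** There is a universal constant $C$ such that $k(n,60m)\le Cn^{3/m}(\ln n)^7$ for all integers $1\le m\le\ln n$.

### Method

Our argument has a parallel in the change of density used by Naor, Pisier and Schechtman [NPS]. In its commutative form, due to Lewis [Le], it says that a $k$-dimensional subspace $E\subset L_1$ has a density $w$ with
$$\int w=k,\qquad |v|\le \|v\|_1\,w\quad\text{for all }v\in E.$$
They use the matrix version of this domination to prove a lower bound in the nuclear norm.

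We use domination to construct embeddings. If all normalized increments of an embedding are dominated by a density of mass $L$, then about $L\log n$ sampled coordinates suffice. Applied to the span of the $n$ points, Lewis's lemma only gives $L\approx n$. We instead obtain domination *locally*, in subspaces of bounded dimension.

1. Each point chooses a random set of boundedly many nearby landmarks. The choice varies so slowly that switching between landmark sets costs almost nothing (Section 3).
2. A landmark set determines a subspace of bounded dimension. Projecting onto it makes each increment dominated by its $L_1$ norm times the Lewis density of that subspace, however concentrated it was before.
3. Alternating these projections with sampling preserves prescribed ranges of distances almost isometrically. The dimension depends essentially only on the ranges preserved, and not on those skipped (Section 4).

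Preserving a $1/\alpha$ fraction of the scales and averaging over the choice gives Theorem 1.

Several ingredients are classical:

- sampling after a change of density [S];
- sampling cuts at a rate inverse to the distance [KOR];
- approximation by conditional expectations of bounded rank [PR];
- telescoping logarithmic volume growth over scales [FRT, LN];
- reusing coordinates for distant scales [As].

The proofs below use only Bernstein's inequality and the cut representation of $L_1$ metrics.

## 2. Preliminaries

Throughout, $|X|=n\ge2$. An *$\ell_1$-pseudometric* on $X$ is a function
$$d(x,y)=\sum_{S\in\Omega}\pi(S)\,|1_S(x)-1_S(y)|,$$
where $\Omega$ is a family of nonempty proper subsets of $X$, called cuts, and $\pi(S)>0$. The metric of every finite subset of $L_1$ has this form [DL]. Put $F(x)(S)=1_S(x)$. Then $\|F(x)-F(y)\|_1=d(x,y)$ in $L_1(\Omega,\pi)$.

When a pair $x,y$ is fixed, we write $d=d(x,y)$ and $\nabla G=G(x)-G(y)$. For a real random variable $\xi$, we write $|\xi|_p=(\mathbb E|\xi|^p)^{1/p}$.

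**Lemma 4 (sampling).** Let $0<\eta\le1$, $L\ge1$ and $k=\lceil30L\eta^{-2}\ln n\rceil$, and suppose $e^p\ge4kn^2$. Let $g:X\to\mathbb R$ be a random function with $|\nabla g|_p\le Ld$ for every pair. Then there is $f:X\to\ell_1^k$ such that, for every pair,
$$\big|\,\|\nabla f\|_1-\mathbb E|\nabla g|\,\big|\le2\eta\max\{d,\mathbb E|\nabla g|\}.$$

*Proof.* Take $f=(g_1,\dots,g_k)/k$, where the $g_i$ are independent copies of $g$. Pairs with $d=0$ have $\nabla f=0$ almost surely. For any other pair, put $\xi=|\nabla g|/d$ and $\xi'=\min\{\xi,eL\}$. Then
$$\mathbb P(\xi\ne\xi')\le e^{-p},\qquad \mathbb E(\xi-\xi')\le Le^{1-p}\le\eta .$$
With probability at least $7/8$, no truncation occurs for any pair in any copy.

We have $\operatorname{Var}\xi'\le eL\,\mathbb E\xi$. By Bernstein's inequality, the empirical mean of $\xi'$ differs from $\mathbb E\xi'$ by more than $\eta\max\{1,\mathbb E\xi\}$ with probability at most $2e^{-k\eta^2/(3eL)}\le2n^{-3}$. A union bound over the pairs finishes the proof. ∎

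**Poisson sampling.** On a finite set with positive weights $\pi$, fix $R>0$ and take independent Poisson variables $N(\omega)$ with means $\pi(\omega)/R$. The *sampling operator at scale $R$* is
$$(Tv)(\omega)=\frac{R\,N(\omega)}{\pi(\omega)}\,v(\omega).$$
For fixed $v$ we have $\mathbb ETv=v$ and $\mathbb E\|Tv\|_1=\|v\|_1$. We also have
$$\big|\,\|Tv\|_1\big|_p\le2\|v\|_1+pR\|v\|_\infty\qquad(p\ge1),\tag{1}$$
$$\mathbb E\Big|\int T\nabla F\Big|\ge d\,e^{-d/R}.\tag{2}$$

To prove (1), let $b=R\|v\|_\infty>0$. Since $e^u-1\le2u$ on $[0,1]$, we get $\mathbb Ee^{\|Tv\|_1/b}\le e^{2\|v\|_1/b}$. Hence $\mathbb P(\|Tv\|_1>2\|v\|_1+bu)\le e^{-u}$, which implies (1).

To prove (2), note that the total count on the cuts separating $x$ from $y$ is 1 with probability $(d/R)e^{-d/R}$. On that event the integral is $\pm R$.

**Reduction to a bounded range of distances.** Call $f$ a *$(\theta,\Delta)$-map* if it is 1-Lipschitz and $\|\nabla f\|\ge\theta d$ whenever $d\ge1/\Delta$.

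**Lemma 5.** Let $0<\eta,\theta\le1$ and let $Y$ be a normed space. Suppose every $n$-point $\ell_1$-pseudometric of diameter at most 1 has a $(\theta,2n/\eta)$-map into $Y$. Put $B=\lceil\log_2(4n/\eta)\rceil$. Then every $n$-point subset of $L_1$ has a map $f$ into $\ell_1^B(Y)$ with
$$(\theta-4\eta)d\le\|\nabla f\|\le d\qquad\text{for all pairs.}$$

*Proof.* Put a cut in class $i\in\mathbb Z$ if the shortest pair it separates has length in $[2^i,2^{i+1})$. Let $d_i$ be the pseudometric defined by the cuts of class $i$. Then $d=\sum_id_i$, and $d_i(x,y)=0$ whenever $d(x,y)<2^i$.

Take a spanning forest of the graph of pairs at distance less than $2^{i+1}$. Every cut of class $i$ separates some edge of this forest. So the class has total weight at most $n2^{i+1}$, and $d_i\le n2^{i+1}$.

After rescaling, the hypothesis gives maps $f_i:X\to Y$ with
$$\theta d_i-\eta2^i\le\|\nabla f_i\|\le d_i\qquad\text{for all pairs.}$$
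Take $f_i=0$ for empty classes. Let the $s$-th component of $f$ be $\sum_{i\equiv s\ (\mathrm{mod}\ B)}f_i$. Clearly $\|\nabla f\|\le d$.

Suppose $2^h\le d<2^{h+1}$. The classes $i>h$ contribute nothing. The classes $i\le h-B$ satisfy $\sum d_i\le4n2^{-B}d\le\eta d$. The remaining $B$ classes lie in different components. Therefore
$$\|\nabla f\|\ge\theta(1-\eta)d-2\eta d-\eta d\ge(\theta-4\eta)d.\qquad∎$$

## 3. Slowly varying landmarks

In this section $(X,d)$ is any $n$-point pseudometric space. For $t>0$, define
$$W_t(x)=\sum_{z\in X}e^{-d(x,z)/t},\qquad q_x^t(z)=\frac{e^{-d(x,z)/t}}{W_t(x)},\qquad H_t(x)=\sum_zq_x^t(z)\frac{d(x,z)}t.$$
The triangle inequality gives
$$q_y^t\ge e^{-2d(x,y)/t}q_x^t\ge\Big(1-\frac{2d(x,y)}t\Big)q_x^t.\tag{3}$$
Also $H_t(x)=t\,\partial_t\ln W_t(x)$ and $1\le W_t(x)\le n$. Hence
$$\int_0^\infty H_t(x)\,\frac{dt}t\le\ln n.\tag{4}$$
We call a random $t$ *log-uniform* on an interval if $\ln t$ is uniformly distributed.

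**Lemma 6 (landmarks).** For all $\eta,\gamma\in(0,1)$ there are $M$ and $n_0$ with the following property. Let $n\ge n_0$, $K=n^\gamma$ and $r>0$. Let $\mathcal Z$ be the family of nonempty sets $Z\subset X$ with $|Z|\le M$ and $\operatorname{diam}Z\le r$. Put
$$e_x(Z)=d(x,Z)+r/K.$$
Then there are probability distributions $(\mu_x)_{x\in X}$ on $\mathcal Z$ such that, for all $x,y$,
$$\sum_Z\mu_x(Z)\,e_x(Z)\le\eta r,\tag{5}$$
$$\sum_Z\big(\mu_x(Z)-\mu_y(Z)\big)_+\,e_x(Z)\le\eta\,d(x,y).\tag{6}$$

The point is that $\eta$ is arbitrarily small while $M$ does not depend on $n$.

*Proof.* It suffices to prove (6) with $6\eta$ in place of $\eta$. Put
$$\lambda=K^{1/5},\qquad\beta=5/\gamma,\qquad\sigma=r/K,\qquad\tau=\lambda^2\sigma.$$
By (4), if $t$ is log-uniform on any interval whose endpoints have ratio $\lambda$, then
$$\mathbb EH_t(x)\le\beta.\tag{7}$$
Each point will propose a set of landmarks and accept it with a certain probability. If it rejects, it uses a single fallback landmark.

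*Step 1: the fallback.* Let $s$ be log-uniform on $[\sigma,\lambda\sigma]$. Define a distribution on singletons by $b_x(\{z\})=\mathbb E_s\,q_x^s(z)$. For large $n$, (7) gives
$$\sum_Z b_xe_x\le\beta\lambda\sigma+\sigma\le\tau.\tag{8}$$
By (3) and (7),
$$\sum_Z(b_x-b_y)_+e_x\le\mathbb E_s\Big[\frac{2d}s\big(sH_s(x)+\sigma\big)\Big]\le2(\beta+1)d.\tag{9}$$

*Step 2: the proposal.* The constants $D\ge2$ and $M$ will be chosen in Step 3. Let $t$ be log-uniform on $[\lambda^3\sigma,\lambda^4\sigma]$. Draw $c$ from $q_x^t$, and then draw $z_1,\dots,z_{M-1}$ independently from $q_c^t$. Propose
$$Z=\{c\}\cup\{z_i:\ d(c,z_i)\le Dt\}.$$
For large $n$ we have $\operatorname{diam}Z\le2D\lambda^4\sigma\le r$, so $Z\in\mathcal Z$.

Let $\nu_x^t$ be the law of $Z$ given $t$. The law of $Z$ given $(t,c)$ does not depend on $x$, so (3) implies
$$\nu_y^t\ge(1-2d/t)_+\,\nu_x^t.\tag{10}$$
Accept the proposal with probability $\psi(u_x)$, where
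$$u_x=\frac{d(x,Z)+\tau}t,\qquad\psi(u)=(1-u^\eta)_+.$$
Define
$$\phi_x(Z)=\mathbb E_t\big[\nu_x^t(Z)\psi(u_x)\big],\qquad h_x=1-\sum_Z\phi_x(Z),\qquad\mu_x=\phi_x+h_xb_x.$$
Thus $h_x$ is the probability of rejection.

We claim that
$$\sum_Z(\phi_x-\phi_y)_+\big(d(x,Z)+\tau\big)\le2\eta d.\tag{11}$$
Fix $t$ and $Z$. Only the case $u_x<1$ can contribute. By (10),
$$\big(\nu_x^t\psi(u_x)-\nu_y^t\psi(u_y)\big)_+\le\nu_x^t\Big[\big(\psi(u_x)-\psi(u_y)\big)_++\frac{2d}t\psi(u_x)\Big].$$
Since $|u_x-u_y|\le d/t$ and $u^\eta$ is concave, the first term in the bracket is at most $\eta u_x^{\eta-1}d/t$. Also $\psi(u_x)\le\eta\ln(1/u_x)$. After multiplication by $d(x,Z)+\tau=tu_x$, the bracket is therefore at most
$$\eta d\,u_x^\eta+2\eta d\,u_x\ln(1/u_x)\le2\eta d.$$
Summing over $Z$ and averaging over $t$ proves (11).

*Step 3: rejection is rare.* We choose the constants so that
$$h_x\le\frac{\eta}{\beta+1}\qquad\text{for every }x.\tag{12}$$
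Jensen's inequality gives $h_x=\mathbb E\min\{1,u_x\}^\eta\le(\mathbb E\min\{1,u_x\})^\eta$. So it suffices to make $\mathbb E\min\{1,u_x\}$ arbitrarily small.

Fix $\kappa\in(0,1)$, and put
$$t'=\kappa^2t,\qquad\rho=e^{-2d(x,c)/t}\,\frac{W_{t'}(x)}{W_t(x)}\in(0,1].$$
By (3) and $t'<t$, we have $q_c^t\ge\rho\,q_x^{t'}$. Moreover $\ln(W_t(x)/W_{t'}(x))=\int_{\kappa^2}^1H_{vt}(x)\,dv/v$. So (7) gives
$$\mathbb E\ln(1/\rho)\le2\beta\big(1+\ln(1/\kappa)\big),\qquad\mathbb EH_{t'}(x)\le\beta.$$

Call $(t,c)$ *good* if $\rho\ge e^{-D}$ and $H_{t'}(x)\le1/(2\kappa)$. In that case, Markov's inequality shows that $q_x^{t'}$ gives mass at least $1/2$ to the ball of radius $\kappa t$ about $x$. Each $z_i$ then falls in that ball with probability at least $e^{-D}/2$.

Any such $z_i$ belongs to $Z$, because $\rho\ge e^{-D}$ forces $d(x,c)\le Dt/2$. If there is such a $z_i$, then $u_x\le\kappa+1/\lambda$. Bounding the probability that $(t,c)$ is not good by Markov's inequality, we obtain
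$$\mathbb E\min\{1,u_x\}\le2\beta\kappa+\frac{2\beta(1+\ln(1/\kappa))}D+\Big(1-\frac{e^{-D}}2\Big)^{M-1}+\kappa+\frac1\lambda.$$
Choose $\kappa$ small, then $D$ large, then $M$ large, and finally $n_0$ large. These choices depend only on $\eta$ and $\gamma$, and they give (12).

*Step 4: conclusion.* Every accepted set has $e_x(Z)\le\lambda^4\sigma=r/\lambda$. Together with (8), this gives (5) for large $n$.

For (6), use
$$(\mu_x-\mu_y)_+\le(\phi_x-\phi_y)_++(h_x-h_y)_+\,b_x+h_y\,(b_x-b_y)_+.$$
Exchanging $x$ and $y$ in (11) gives $(h_x-h_y)_+\le\sum_Z(\phi_y-\phi_x)_+\le2\eta d/\tau$. Now multiply the displayed inequality by $e_x$ and sum over $Z$. Each of the three terms contributes at most $2\eta d$: the first by (11), the second by (8), and the third by (9) and (12). ∎

## 4. Preserving prescribed ranges of distances

**Proposition 7.** Fix $\varepsilon,\gamma\in(0,1)$. Let $n$ be sufficiently large in terms of $\varepsilon$ and $\gamma$, and put $K=n^\gamma$. Let $J\in\{1,2\}$ and let $0<r_j\le R_j$ for $1\le j\le J$. If $J=2$, assume $R_1\le r_2/K^3$. Assume also that
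$$Q:=\prod_{j=1}^J\frac{R_j}{r_j}\le n^3.$$
Then every $n$-point $\ell_1$-pseudometric has a 1-Lipschitz map $f$ into $\ell_1^k$, with $k\le K^{11}Q$, such that
$$\|\nabla f\|_1\ge(1-\varepsilon)d\qquad\text{whenever }d\in\bigcup_{j=1}^J[Kr_j,\ R_j/K].$$

*Proof.* Put $\eta=\varepsilon/21$. For each $j$, apply Lemma 6 with $r=r_j$ to obtain $\mu_x^j$ and $e_x^j$. Since $M$ does not depend on $n$, we may assume $K\ge\max\{4^M,5/\eta\}$. Fix a point $c_Z$ in each landmark set $Z$.

Add to $\Omega$ one point $*$ of weight $r_J$, and set $F(x)(*)=0$. All norms and integrals below are on this enlarged space.

**Step 1: local operators.** A landmark set $Z$ partitions $\Omega$ into at most $2^M$ *atoms*, according to the value of $S\cap Z$. Each $F(z)$ with $z\in Z$ is constant on atoms.

The space of functions constant on atoms has Lewis density $\sum_A1_A/\pi(A)$. We need this density to be bounded, so we treat small atoms separately. At stage $j$, call an atom *heavy* if $\pi(A)\ge r_j/K^2$, and *light* otherwise. Define $P_Z^jv$ as follows:

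- on a heavy atom, it is the average of $v$ over that atom;
- on a light atom, it is zero;
- at $*$, it is $1/\pi(*)$ times the integral of $v$ over $*$ and all the light atoms.

This is a linear operator, and
$$\int P_Z^jv=\int v,\qquad\|P_Z^jv\|_1\le\|v\|_1,\qquad r_j\|P_Z^jv\|_\infty\le K^2\|v\|_1.\tag{13}$$

**Step 2: the random function.** Let $T_1,\dots,T_J$ be independent sampling operators at scales $R_1,\dots,R_J$. Put $T_0=\mathrm{Id}$, $G_0=F$ and $r_0=0$. For $1\le j\le J$, define
$$G_j(x)=\sum_Z\mu_x^j(Z)\Big[F(c_Z)+P_Z^jT_{j-1}\big(G_{j-1}(x)-F(c_Z)\big)\Big].$$
Finally, set
$$g(x)=\int T_JG_J(x).$$
The map $G_j$ depends only on $T_1,\dots,T_{j-1}$, so it is independent of $T_j$.

Fix a stage $j$ and drop the superscript $j$. Write the bracket above as $F(x)+V_Z(x)$, where
$$V_Z(x)=F(c_Z)-F(x)+P_ZT_{j-1}\big(G_{j-1}(x)-F(c_Z)\big).\tag{14}$$
Thus $G_j(x)-F(x)=\sum_Z\mu_x(Z)V_Z(x)$.

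For a pair $x,y$, let $\delta=\sum_Z(\mu_x-\mu_y)_+=\sum_Z(\mu_y-\mu_x)_+$. By (6),
$$\delta\le\min\{1,\ \eta Kd/r_j\}.\tag{15}$$
Separating the common part of $\mu_x$ and $\mu_y$, which has mass $1-\delta$, gives the identity
$$\begin{aligned}\nabla G_j={}&\sum_Z\min\{\mu_x,\mu_y\}\,P_ZT_{j-1}\nabla G_{j-1}+\delta\,\nabla F\\&+\sum_Z(\mu_x-\mu_y)_+V_Z(x)-\sum_Z(\mu_y-\mu_x)_+V_Z(y).\end{aligned}\tag{16}$$

**Step 3: first moments.** We prove by induction on $j$ that
$$\mathbb E\|V_Z(x)\|_1\le2e_x(Z),\qquad\mathbb E\|G_j(x)-F(x)\|_1\le r_j.\tag{17}$$
The second bound is trivial for $j=0$. For $j\ge1$, it follows from the first bound and (5).

To prove the first bound, let $z\in Z$ be nearest to $x$, and put $w=F(z)-F(c_Z)$. Then
$$V_Z(x)=P_ZT_{j-1}\big(G_{j-1}(x)-F(z)\big)+\big(F(z)-F(x)\big)+\big(P_ZT_{j-1}w-w\big).$$
By induction, the first two terms have total expected norm at most
$$r_{j-1}+2d(x,Z)\le r_j/K+2d(x,Z).$$

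The function $w$ is a signed sum of indicators of at most $2^M$ atoms. Each of these atoms has weight at most $d(z,c_Z)\le r_j$. We bound $\mathbb E\|P_ZT_{j-1}1_A-1_A\|_1$ for such an atom $A$.

- If $A$ is light, it is at most $2\pi(A)\le2r_j/K^2$.
- If $A$ is heavy and $j=1$, it is zero.
- If $A$ is heavy and $j=2$, it equals $\mathbb E|R_1N(A)-\pi(A)|\le\sqrt{R_1\pi(A)}\le r_jK^{-3/2}$. Here $N(A)$ is the total Poisson count on $A$.

The third term therefore has expected norm at most $2^Mr_jK^{-3/2}\le r_j/K$. This proves (17).

By (6) and (17), the second line of (16) has expected norm at most $4\eta d$. Hence
$$\mathbb E\|\nabla G_j\|_1\le(1-\delta)\,\mathbb E\|\nabla G_{j-1}\|_1+\delta d+4\eta d.$$
Since $J\le2$, every pair satisfies
$$\mathbb E|\nabla g|\le\mathbb E\|\nabla G_J\|_1\le(1+8\eta)d.\tag{18}$$

**Step 4: the lower bound.** Put $g_j=\int G_j$ for $j\le J$, and $g_{J+1}=g$. The operators $P_Z$ preserve integrals, and $\mathbb ET_j=\mathrm{Id}$. Consequently
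$$\mathbb E[g_{j+1}\mid T_1,\dots,T_{j-1}]=g_j.$$
Jensen's inequality then gives $\mathbb E|\nabla g|\ge\mathbb E|\nabla g_{j+1}|$ for $1\le j\le J$.

Suppose $Kr_j\le d\le R_j/K$. By (2) and (17),
$$\mathbb E\Big|\int T_j\nabla G_j\Big|\ge de^{-1/K}-2r_j\ge(1-3/K)d.$$
If $j=J$, the left side is $\mathbb E|\nabla g|$. If $j<J$, integrate (16) at stage $j+1$. There $\delta\le1/K$ by (15), so
$$\mathbb E|\nabla g_{j+1}|\ge(1-\delta)(1-3/K)d-\delta d-4\eta d.$$
Since $K\ge5/\eta$, in both cases
$$\mathbb E|\nabla g|\ge(1-5\eta)d.\tag{19}$$

**Step 5: high moments.** This step shows that the skipped scales do not contribute to the dimension. Take $p=K$, and put
$$L_0=1,\qquad L_j=K^5\,\frac{R_j}{r_j}\,L_{j-1}.$$
We claim that, for all $x,y,z\in X$,
$$\big|\,\|T_j\nabla G_j\|_1\big|_p\le L_jd,\qquad\big|\,\|T_j(G_j(x)-F(z))\|_1\big|_p\le L_j\big(d(x,z)+r_j\big).\tag{20}$$
Both bounds hold for $j=0$. Assume them for $j-1$, and define a norm on random vectors by
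$$[v]=\big|\,\|v\|_1+r_j\|v\|_\infty\big|_p.$$
We have $[F(x)-F(z)]\le d(x,z)+r_j$. By (13), we also have $[P_Zv]\le(1+K^2)\,\big|\|v\|_1\big|_p$.

Use (14), the induction hypothesis, and $d(x,c_Z)\le d(x,Z)+r_j$. This gives
$$[V_Z(x)]\le(2+K^2)L_{j-1}\big(d(x,Z)+2r_j\big)\le4K^3L_{j-1}\,e_x(Z).$$
Substituting into (16), and using (6) and (15), we get
$$[\nabla G_j]\le(1+K^2)L_{j-1}d+(1+\eta K)d+8\eta K^3L_{j-1}d\le K^4L_{j-1}d.$$
Similarly, (5) gives
$$[G_j(x)-F(z)]\le d(x,z)+r_j+4\eta K^3L_{j-1}r_j\le K^4L_{j-1}\big(d(x,z)+r_j\big).$$

If $v$ is independent of $T_j$, then (1), applied conditionally on $v$, gives
$$\big|\,\|T_jv\|_1\big|_p\le K\,\frac{R_j}{r_j}\,[v].$$
This proves (20). In particular, every pair satisfies
$$|\nabla g|_p\le K^{10}Q\,d.$$

**Step 6: sampling.** Apply Lemma 4 with $L=K^{10}Q$ and $p=K$. For large $n$, the resulting dimension satisfies $k\le K^{11}Q$. Since $Q\le n^3$, the condition $e^p\ge4kn^2$ also holds.

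By (18), the resulting map is $(1+12\eta)$-Lipschitz. By (19), it retains a factor of at least $1-9\eta$ on the prescribed ranges. Divide the map by $1+12\eta$, and note that $(1-9\eta)/(1+12\eta)\ge1-21\eta=1-\varepsilon$. ∎

## 5. Proofs of Theorems 1 and 2

Fix integers $1\le a<m$, a small $\eta>0$, and $0<\gamma\le1/(5m)$. Let $n$ be large, and put
$$\Delta=2n/\eta,\qquad\Lambda=\Delta^{1/m},\qquad K=n^\gamma.$$
Note that $\Lambda\ge K^5$.

Consider an $n$-point $\ell_1$-pseudometric of diameter at most 1. Divide $[1/\Delta,1]$ into $m$ consecutive closed blocks, each with endpoint ratio $\Lambda$. Order the blocks cyclically, and consider the $m$ arcs consisting of $a$ consecutive blocks.

The union of the blocks of an arc is either one interval, or two intervals separated by a gap of ratio at least $\Lambda$. For each such interval $[u_j,v_j]$, put $r_j=u_j/K$ and $R_j=Kv_j$. Since $\Lambda\ge K^5$, the separation hypothesis of Proposition 7 holds. Also $Q\le K^4\Lambda^a\le n^3$.

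Proposition 7 with $\varepsilon=\eta$ therefore gives 1-Lipschitz maps
$$f_1,\dots,f_m:X\to\ell_1^k,\qquad k\le K^{15}\Delta^{a/m}.$$
Every block lies in $a$ arcs. So every pair with $d\ge1/\Delta$ satisfies $\|\nabla f_i\|_1\ge(1-\eta)d$ for at least $a$ indices $i$.

We combine these maps in two ways and then apply Lemma 5. In both cases, for large $n$, the final dimension is at most
$$BmK^{15}\Delta^{a/m}\le n^{a/m+16\gamma}.\tag{21}$$

**Proof of Theorem 1.** The map $(f_1,\dots,f_m)/m$ into $\ell_1^{mk}$ is a $\big((1-\eta)a/m,\ \Delta\big)$-map. Choose $a/m\in(1/\alpha,1)$, and then choose $\eta$ so small that
$$(1-\eta)\frac am-4\eta\ge\frac1\alpha.$$
Lemma 5 gives an embedding into $\ell_1^{Bmk}$ with distortion at most $\alpha$. The exponent in (21) can be made arbitrarily close to $1/\alpha$. ∎

**Proof of Theorem 2.** Take $a=1$. The map $(f_1,\dots,f_m)$ into $\ell_\infty^m(\ell_1^k)$ is a $(1-\eta,\Delta)$-map. Lemma 5 gives an embedding into $\ell_1^B(\ell_\infty^m(\ell_1^k))$ with distortion at most $1/(1-5\eta)$. This is at most $1+\varepsilon$ for small $\eta$. The exponent $1/m+16\gamma$ in (21) can be made arbitrarily small. ∎

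## 6. Proof of Theorem 3

Constant factors may now be lost, so single landmarks suffice. Put
$$\eta=\frac1{240m},\qquad\Delta=\frac{2n}\eta,\qquad K=20m\Delta^{1/m}=O(mn^{1/m}).$$
Consider an $n$-point $\ell_1$-pseudometric of diameter at most 1. The intervals $[K^{-j},K^{1-j}]$ for $1\le j\le m$ cover $[1/\Delta,1]$.

For each $j$, let $s$ be log-uniform on $[K^{-j-2},K^{-j-1}]$, and define
$$b_x=\mathbb E_s\,q_x^s,\qquad\beta_j(x)=\mathbb E_sH_s(x),\qquad G_j(x)=\sum_zb_x(z)F(z).$$
The ranges of $s$ have disjoint interiors, so (4) gives $\sum_j\beta_j(x)\le\ln n/\ln K\le m$. In particular,
$$\|G_j(x)-F(x)\|_1\le K^{-j-1}\beta_j(x)\le K^{-j}/20.$$

With $\delta=\sum_z(b_x-b_y)_+$, we have
$$\nabla G_j=\delta\nabla F+\sum_z(b_x-b_y)_+\big(F(z)-F(x)\big)-\sum_z(b_y-b_x)_+\big(F(z)-F(y)\big).$$
By (3), and because $F$ takes values in $\{0,1\}$,
$$\|\nabla G_j\|_1\le\big(1+2\beta_j(x)+2\beta_j(y)\big)d,\qquad\|\nabla G_j\|_\infty\le\delta\le2K^{j+2}d.$$

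Let $g_j=\int TG_j$, where $T$ is the sampling operator at scale $K^{1-j}$. Then:

- $\mathbb E|\nabla g_j|\le\|\nabla G_j\|_1$ for every pair;
- $|\nabla g_j|_p\le3pK^3d$ for every pair and every $p\ge1$, by (1);
- $\mathbb E|\nabla g_j|\ge d/e-d/10\ge d/4$ when $K^{-j}\le d\le K^{1-j}$, by (2).

Apply Lemma 4 with accuracy parameter $1/40$ and $p=C_0\ln n$, for a sufficiently large universal constant $C_0$. This gives maps $f_j$ of dimension $O(K^3\ln^2n)$.

Their $\ell_1$-direct sum has Lipschitz constant at most $\frac{21}{20}\cdot5m\le6m$. It maps every pair with $d\ge1/\Delta$ to distance at least $d/5$. Dividing by $6m$ gives a $(1/(30m),\Delta)$-map.

Lemma 5 now yields distortion at most $60m$, in dimension
$$O(mK^3\ln^3n)=O(n^{3/m}\ln^7n).\qquad∎$$

## 7. What remains open

These results do not determine the exact exponent of $k(n,\alpha)$. For large $\alpha$, it lies between $c/\alpha^2$ and $1/\alpha$. For $\alpha=1+\varepsilon$, it lies between $1-O(1/\log(1/\varepsilon))$ and $1/(1+\varepsilon)$. Naor's conjecture of polylogarithmic dimension for general normed targets also remains open.
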